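\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Generic blow up for semilinear heat equations]{Generic blow up of solutions of semilinear heat equations, for all exponents and dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 \textit{Mathematics Subject Classification:} 35K58, 35B44, 35B40, 35B35.}
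\thanks{\textit{Keywords:} semilinear heat equation, finite-time blow-up, sign-changing solutions, generic behavior.}

\begin{abstract}
We study the Dirichlet problem for
\[
v_t-\Delta v=|v|^{p-1}v
\]
in a smooth bounded domain of $\R^N$, for arbitrary $N\ge1$ and $p>1$ and for initial values of any sign. We prove that, outside a closed, nowhere dense set of initial values of measure zero, the solution either tends to zero or blows up at exactly one point, at the rate of the ordinary differential equation and with the nondegenerate profile. Thus type II blow-up, nonconstant self-similar profiles, multiple blow-up points and degenerate profiles are all exceptional, also above the Sobolev exponent. The nondegenerate single-point blow-up is generic for the Cauchy problem as well. The proof reads the shape of the singularity off the first two derivatives of the blow-up time with respect to the initial value.
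\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the problem
\begin{equation}\label{P}
\left\{\begin{array}{ll}
v_t-\Delta v=|v|^{p-1}v&\mbox{in }\Omega\times(0,T)\\
v=0&\mbox{on }\partial\Omega\times(0,T)\\
v(0)=v_0&\mbox{in }\Omega.
\end{array}\right.
\end{equation}
Here $\Omega\subset\R^N$, $N\ge1$, is a smooth bounded domain, $p>1$, and $v_0$ lies in the space $C_0(\Omega)$ of continuous functions on $\overline\Omega$ vanishing on $\partial\Omega$. Each $v_0$ generates a unique solution on a maximal interval $[0,T_{v_0})$, and the phase space splits into
\[
\cG=\{v_0:\ T_{v_0}=+\infty\},\qquad \cB=\{v_0:\ T_{v_0}<+\infty\}.
\]
We write $\cG_0\subset\cG$ for the open set of initial values whose solution tends uniformly to zero.

For sign-changing data this splitting is intricate. Cazenave, Dickstein and Weissler \cite{CDW} found sign-changing stationary solutions $u$ in a ball such that $\lambda u\in\cB$ for all $\lambda\neq1$ close to $1$, so that $\cG$ is not star-shaped. The phenomenon was extended to general domains in \cite{MPS}, to the disk in \cite{DPS}, and to non radial planar domains by De Marchis and Ianni \cite{DI}.

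The set $\cB$, in turn, contains singularities of many kinds. A solution may blow up at several points \cite{Me}, on a sphere \cite{GK89}, or with an arbitrarily flat profile \cite{BK}. When $p\ge p_S=\frac{N+2}{N-2}$ it may also blow up faster than the solutions of $v'=v^p$ (type II blow-up, \cite{HV94,Sc}), and when $p>p_S$ it may follow a nonconstant self-similar solution \cite{CRS}; see \cite{QS} for a survey. A basic question about the phase space is which of these behaviors occur for typical initial values.

To state the answer, set $\beta=\frac1{p-1}$ and $\kappa=\beta^\beta$. Let $T=T_{v_0}<\infty$. A point $a\in\overline\Omega$ is a \emph{blow-up point} if $v$ is unbounded near $(a,T)$. For any $a\in\overline\Omega$ we use the similarity variables
\begin{equation}\label{sim}
w_a(y,s)=(T-t)^\beta v(x,t),\qquad y=\frac{x-a}{\sqrt{T-t}},\qquad s=-\log(T-t).
\end{equation}
We extend $w_a$ by zero outside $\Omega_s=e^{s/2}(\Omega-a)$, and we put $\rho(y)=(4\pi)^{-N/2}e^{-|y|^2/4}$. Let $\cN^+$ be the set of $v_0\in\cB$ with the following three properties:
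\begin{itemize}
\item[(a)] $-C\le v\le C(T-t)^{-\beta}$ for some $C>0$;
\item[(b)] $v$ has exactly one blow-up point $a$, and $a\in\Omega$;
\item[(c)] $\displaystyle w_a(y,s)=\kappa-\frac{\kappa}{4ps}\,(|y|^2-2N)+o\Big(\frac1s\Big)$ in $L^2(\rho\,dy)$ as $s\to+\infty$.
\end{itemize}
Let $\cN^-=-\cN^+$. Property (c) is the behavior of the solutions constructed in \cite{BK,MZ97}, whose profile is $\big(p-1+\frac{(p-1)^2}{4p}\frac{|y|^2}{s}\big)^{-\beta}$. Finally, we call $\psi\in C_0(\Omega)$ a \emph{positive direction} if $\psi\ge c\,d$ for some $c>0$, where $d(x)=\mathrm{dist}(x,\partial\Omega)$.

Our main theorem reads as follows.

\begin{theorem}\label{main}
Let $N\ge1$, $p>1$, and let $\Omega\subset\R^N$ be a smooth bounded domain. Then $\cN^+$ and $\cN^-$ are open, and the closed set
\[
\cE=C_0(\Omega)\setminus(\cG_0\cup\cN^+\cup\cN^-)
\]
is nowhere dense. Moreover, let $(\psi_j)$ be any sequence of positive directions with dense linear span. Then $\cE\subset\bigcup_j\cE_j$, where each $\cE_j$ is a Borel set which meets every line parallel to $\psi_j$ in a set of Lebesgue measure zero.
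\end{theorem}

The last assertion says that $\cE$ is negligible also in the sense of measure.

\begin{corollary}\label{random}
Let $v_0\in C_0(\Omega)$, and let $X_j$ be independent real random variables, each having a density, such that $\sum_jX_j\psi_j$ converges almost surely in $C_0(\Omega)$. Then $v_0+\sum_jX_j\psi_j\in\cG_0\cup\cN^+\cup\cN^-$ almost surely.
\end{corollary}

In particular the complement of $\cE$ is prevalent in the sense of \cite{HSY}. The $X_j$ may be taken nonnegative, so the result also holds within the class of nonnegative data. A single direction would not suffice: radial solutions in an annulus of $\R^2$ never blow up at just one point.

For the Cauchy problem, with the sets $\cB$ and $\cN^\pm$ defined in the same way, we obtain the following.

\begin{theorem}\label{cauchy}
Let $\Omega=\R^N$, $N\ge1$, $p>1$. Then $\cN^+\cup\cN^-$ is open in $C_0(\R^N)$ and dense in $\cB$.
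\end{theorem}

Let us compare these statements with earlier work. For $N=1$ and nonnegative solutions of the Cauchy problem, the genericity of the behavior (a)--(c) is a theorem of Herrero and Vel\'azquez \cite{HV}. It has long been expected in higher dimensions, but we are not aware of a proof, even for positive solutions and $p<p_S$. Stability was proved in \cite{MZ97} for the solutions constructed there, and in \cite{FKMZ} for general solutions with this profile and subcritical exponents. For radial solutions with $p>p_S$, Matano and Merle \cite{MM} showed that type I blow-up with a constant limit of $w_a$ is generic. Without symmetry, the instability of nonconstant self-similar solutions was studied in \cite{WWW}, after the model of \cite{CM}. Related genericity results for the mean curvature flow are in \cite{CCMS,SX,Sz}.

The blow-up results of \cite{CDW,MPS,DPS,DI} come from testing a perturbation of a stationary solution against the first eigenfunction of the linearized operator. We test perturbations of a blow-up solution against positive solutions of the adjoint linearized equation. The conclusions are then drawn from the function $T(q)=T_{v_0+q\psi}$, for a positive direction $\psi$, in three stages.
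\begin{itemize}
\item On the relevant half-line $T$ is monotone, hence differentiable almost everywhere. Where it is differentiable, the blow-up is of type I and $w_a\to\kappa$.
\item Each blow-up point yields a linear functional of $\psi$ which must equal $T'$. Different points yield different functionals, so the blow-up point is unique.
\item By convexity of the nonlinearity near the singularity, $T$ lies below a tangent parabola at almost every point. Hence it has a second order expansion, in the approximate sense, almost everywhere. A degenerate profile is incompatible with such expansions.
\end{itemize}
The use of ordered families together with a measure theoretic lemma is inspired by \cite{FRS,CCMS}. No Liouville theorem is needed, and for this reason the Sobolev exponent plays no role.

\medskip

The rest of the paper is arranged as follows. Section \ref{sPre} contains estimates for ordered families and for linear equations in Gaussian spaces. Section \ref{sBlow} describes the solution near a blow-up point, and Section \ref{sLin} the linearized equation. In Section \ref{sSuff} we find a sufficient condition for (a)--(c) and show that it holds almost everywhere. Section \ref{sMain} proves the openness and completes the proof of Theorem \ref{main}. Section \ref{sCauchy} treats the Cauchy problem.

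\section{Preliminary results}\label{sPre}

We use the following notation:
\begin{itemize}
\item $f(v)=|v|^{p-1}v$;
\item $\cB^+$ is the set of $v_0\in\cB$ whose solution is bounded from below, and $\cB^-=-\cB^+$;
\item $\la\cdot,\cdot\ra$ and $\|\cdot\|_r$, $r<\infty$, refer to the measure $\rho\,dy$, and $\|\cdot\|=\|\cdot\|_2$;
\item $\cL_0=\Delta-\frac y2\cdot\nabla$ and $\cL=\cL_0+1$;
\item $\varpi(s)$ is any quantity bounded by $C\exp(-ce^s)$.
\end{itemize}
The function $w=w_a$ solves $w_s=\cL_0w-\beta w+f(w)$ in $\Omega_s$. If $w$ is bounded, parabolic estimates bound $\nabla w$ and $\nabla^2w$ in $\Omega_s$ for large $s$ and give local compactness in $C^2$. The linearization of \eqref{P} at $v$ is
\begin{equation}\label{lin}
\phi_t=\Delta\phi+f'(v)\phi\ \mbox{ in }\Omega,\qquad\phi=0\ \mbox{ on }\partial\Omega .
\end{equation}

\subsection{Ordered families}
Fix $v_0$ and a positive direction $\psi$. Let $v^q$ be the solution with initial value $v_0+q\psi$, and let $T(q)$ be its existence time. Then $\partial_qv^q$ solves \eqref{lin} with $v=v^q$ and initial value $\psi$. Since $f'\ge0$, on bounded time intervals we have
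\begin{equation}\label{hopf}
\partial_qv^q\ge e^{t\Delta}\psi\ge c\,d .
\end{equation}
The first lemma is the argument of Friedman and McLeod \cite{FM}, with $\partial_qv$ in place of $v_t$; compare also \cite{BCMR}.

\begin{lemma}\label{FMl}
Let $I$ be a compact interval. There are $t_0,c,C>0$ such that the $v^q$, $q\in I$, are uniformly bounded on $[0,t_0]$ and, for $q<q'$ in $I$ and $t_0\le t<\min\{T(q),T(q')\}$,
\begin{equation}\label{order}
v^q\le C(q'-q)^{-\beta},\qquad v^{q'}\ge-C(q'-q)^{-\beta},\qquad v^{q'}-v^q\ge c\,(q'-q)\,\big((v^q)^+\big)^p .
\end{equation}
\end{lemma}

\begin{proof}
For small $t_0>0$ we have $|v^q(t_0)|\le Cd$ on $I$. By \eqref{hopf},
\begin{equation}\label{key}
\partial_qv^q\ge c\,|v^q|^p
\end{equation}
at time $t_0$. The function $g(v)=|v|^p$ is convex and satisfies $g'f=f'g$. Hence $|v^q|^p$ is a weak subsolution of \eqref{lin}, and \eqref{key} holds for all $t\in[t_0,T(q))$. By comparison, all the solutions between $v^q$ and $v^{q'}$ exist at time $t$. Integrating \eqref{key} in the parameter gives \eqref{order}.
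\end{proof}

\begin{lemma}\label{line}
There are $q_-\le q_+$ in $[-\infty,+\infty]$ such that $v_0+q\psi$ lies in $\cB^-$ for $q<q_-$, in $\cG_0$ for $q_-<q<q_+$, and in $\cB^+$ for $q>q_+$. The function $T$ is decreasing on $(q_+,+\infty)$.
\end{lemma}

\begin{proof}
Suppose that $v^q$ is unbounded from above and let $q'>q$. By \eqref{order}, $T(q')<T(q)$. Then $v^{q'}\ge v^q$ is bounded from below, so $v_0+q'\psi\in\cB^+$. The symmetric statement holds if $v^q$ is unbounded from below. This defines $q_\pm$, and the solutions with $q_-<q<q_+$ are global and bounded.

Let $q_-<q<q'<q_+$. Every sequence $t_k\to\infty$ has a subsequence along which $v^q$ and $v^{q'}$ converge to stationary solutions $U$ and $U'$. If $U^+\not\equiv0$, then $Z=U'-U\ge c(U^+)^p$ is a positive solution of $-\Delta Z=VZ$, where $V=(f(U')-f(U))/Z$. Hence $\int|\nabla U^+|^2\ge\int V(U^+)^2$. Since $V\ge pU^{p-1}$ where $U>0$, this gives $\int(U^+)^{p+1}\ge p\int(U^+)^{p+1}$, which is absurd. In the same way $U^-\equiv0$. Thus $v^q(t)\to0$.
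\end{proof}

\subsection{Linear equations in Gaussian spaces}
The eigenvalues of $\cL$ in $L^2(\rho\,dy)$ are $1-\frac k2$, $k\ge0$, with Hermite polynomials of degree $k$ as eigenfunctions. We denote by $P_+,P_0,P_-$ the projections on the positive, zero and negative spectrum. The kernel consists of the functions
\[
H_A(y)=Ay\cdot y-2\operatorname{tr}A,\qquad A\ \mbox{a symmetric matrix},
\]
and we write $|A|$ for the operator norm. A direct computation gives, for $g,g'\in\R^N$,
\begin{equation}\label{wick}
P_0(H_A^2)=8H_{A^2},\qquad\la H_A\,(g\cdot y),g'\cdot y\ra=4\la Ag\cdot y,g'\cdot y\ra .
\end{equation}
We use Nelson's inequality \cite{Ne} and a consequence of Mehler's formula:
\begin{equation}\label{nelson}
\|e^{t\cL_0}g\|_{1+e^t}\le\|g\|,\qquad |e^{\cL_0}g(y)|\le Ce^{|y|^2/8}\|g\| .
\end{equation}
Let $Y_t$ be the stationary Ornstein--Uhlenbeck process generated by $\cL_0$. The two-function form of Nelson's inequality is $\mathbb E|F(Y_0)G(Y_1)|\le\|F\|_r\|G\|_r$ with $r=1+e^{-1/2}$.

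For $|V|\le K$, let $\cU(s,s')$ be the evolution operator of $\Phi_s=(\cL+V)\Phi$. The equation is posed either in $\R^N$, or in $\Omega_s$ with Dirichlet conditions and $d(a)\ge d_0>0$. In both cases $\cU(s,s')$ and its adjoint preserve positivity and are dominated by $e^{K(s-s')}e^{(s-s')\cL}$.

\begin{lemma}\label{FK}
Let $\nu=\sup_{[s,s+1]}\|V\|_6$. Then, as operators on $L^2(\rho\,dy)$,
\begin{equation}\label{FK1}
\|\cU(s+1,s)-e^{\cL}\|\le C\nu+\varpi(s).
\end{equation}
If $g,g'$ have norm one and are both constant $(k=0)$ or both linear $(k=1)$, then
\begin{equation}\label{FK2}
\la\cU(s+1,s)g,g'\ra=e^{1-\frac k2}\Big(\la g,g'\ra+\int_s^{s+1}\la Vg,g'\ra\Big)+O(\nu^2)+\varpi(s).
\end{equation}
The constants depend on $K$ and $d_0$. In $\R^N$ the terms $\varpi(s)$ are absent.
\end{lemma}

\begin{proof}
By the Feynman--Kac formula, $\la\cU(s+1,s)g,g'\ra=e\,\mathbb E[g'(Y_0)g(Y_1)\Xi]$. Here $\Xi=\exp\int_0^1V(Y_t,s+1-t)\,dt$ if the path stays in the domain, and $\Xi=0$ otherwise. The exit probability is $\varpi(s)$, so $\|\Xi-1\|_{L^6}\le C\nu+\varpi(s)$. Since $\frac65(1+e^{-1/2})<2$, we have $\|g'(Y_0)g(Y_1)\|_{L^{6/5}}\le\|g\|\|g'\|$, and \eqref{FK1} follows by H\"older's inequality. Expanding the exponential to first order gives \eqref{FK2}.
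\end{proof}

The next lemma is a variant of the regularity criterion of Giga and Kohn \cite{GK89}. In it, $T$ need not be the maximal existence time.

\begin{lemma}\label{epsreg}
For every $M$ there are $\eps_0,C>0$ with the following property. Let $v$ solve \eqref{P} on $[0,T)$ with $|v|\le M(T-t)^{-\beta}$, let $a\in\overline\Omega$, and suppose that $\|w_a^+(s_0)\|<\eps_0$. Then $v(a,t)\le Ce^{\beta s_0}$ for $T-e^{-s_0}\le t<T$. In particular, $v$ is bounded from above near $(a,T)$.
\end{lemma}

\begin{proof}
The function $w^+=w_a^+$ is a subsolution in $\R^N$ of $\Phi_s=(\cL_0-\beta+V)\Phi$, where $V=(w^+)^{p-1}$. On $[s,s+1]$ we have $\|V\|_6\le C\|w^+(s)\|^\theta$ with $\theta=\min\{p-1,\frac13\}$. By \eqref{FK1},
\[
\|w^+(s+1)\|\le e^{-\beta}\big(1+C\|w^+(s)\|^\theta\big)\|w^+(s)\| .
\]
If $\eps_0$ is small, $\|w^+\|$ decays exponentially, so the correction factors have a finite product. Thus $\|w^+(s)\|\le Ce^{-\beta(s-s_0)}$. By \eqref{nelson}, $w^+(0,s+1)\le C\|w^+(s)\|$, which proves the bound. The last claim holds because the hypothesis is an open condition on $a$.
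\end{proof}

\section{Asymptotic analysis at a blow-up point}\label{sBlow}

\subsection{Convergence to the constant}
We say that $v_0$ is \emph{$\psi$-differentiable} if $q_+<0$ and $T(q)$ is differentiable at $q=0$. By Lemma \ref{line} and Lebesgue's theorem on monotone functions, $v_0+q\psi$ is $\psi$-differentiable for almost every $q>q_+$.

\begin{proposition}\label{const}
Let $v_0$ be $\psi$-differentiable. Then {\rm(a)} holds. Every blow-up point $a$ lies in $\Omega$, $w_a(s)\to\kappa$ in $C^2_{loc}(\R^N)$ as $s\to\infty$, and $v(x,t)\to+\infty$ as $(x,t)\to(a,T)$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \textsl{The rate.}
There is $L>0$ such that $T(q')\ge T-Lq'$ for small $q'>0$. For $t$ near $T$ we apply \eqref{order} with $q'=\frac{T-t}{2L}$ and obtain
\begin{equation}\label{typeI}
v^\delta(t)\le C(T-t)^{-\beta}\qquad\mbox{for }0\le\delta\le\frac{T-t}{4L}.
\end{equation}
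The case $\delta=0$ gives (a).

\smallskip
\textbf{Step 2.} \textsl{The limits of $w=w_a$ are stationary.}
The energy $E=\int\big(\frac12|\nabla w|^2+\frac\beta2w^2-\frac{|w|^{p+1}}{p+1}\big)\rho$ is bounded. By \cite{GK87} it satisfies
\[
E'(s)=-\int_{\Omega_s}w_s^2\rho-\frac14\int_{\partial\Omega_s}(y\cdot\mathbf n)\,|\nabla w|^2\rho ,
\]
where $\mathbf n$ is the outer normal. The exterior ball condition gives $y\cdot\mathbf n\ge-Ce^{-s/2}|y|^2$. Therefore $\int^\infty\!\!\int w_s^2\rho<\infty$. Every sequence $s_k\to\infty$ thus has a subsequence along which $w(s_k+s)$ converges locally uniformly to a bounded solution $W\ge0$ of
\[
\cL_0W-\beta W+W^p=0\ \mbox{ in }D,\qquad W=0\ \mbox{ on }\partial D .
\]
Here $D=\R^N$ if $a\in\Omega$, and $D$ is the tangent half-space if $a\in\partial\Omega$.

\smallskip
\textbf{Step 3.} \textsl{The limits are constant.}
Since $a$ is a blow-up point, Lemma \ref{epsreg} excludes $W\equiv0$. So $W>0$ in $D$. Let $\mu$ be the largest Dirichlet eigenvalue of $\cL_W=\cL_0-\beta+pW^{p-1}$ in $L^2(D,\rho\,dy)$, and let $\varphi_1>0$ be an eigenfunction.

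Given a small $\theta>0$, define $S$ by $e^{-S}=4L\theta$, and rescale $v^{\delta_k}$, $\delta_k=\theta e^{-s_k}$, by \eqref{sim}. By \eqref{typeI}, these functions, shifted in time by $s_k$, converge along a subsequence for $0\le s\le S$ to a solution $\widetilde W$. It satisfies $W\le\widetilde W\le C$, with $C$ independent of $\theta$. Put $Z=\widetilde W-W$. By convexity $Z_s\ge\cL_WZ$, and by \eqref{order} $Z(0)\ge c\theta W^p$. Hence
\[
c\,\theta\,e^{\mu S}\la W^p,\varphi_1\ra\le\la Z(S),\varphi_1\ra\le C .
\]
Letting $\theta\to0$ we get $\mu\le1$. On the other hand,
\[
\cL_W(W^p)=W^p+p(p-1)W^{p-2}|\nabla W|^2 .
\]
So the Rayleigh quotient of $W^p$ exceeds $1$ unless $\nabla W\equiv0$. We conclude that $D=\R^N$ and $W\equiv\kappa$.

\smallskip
\textbf{Step 4.} \textsl{The last assertion.}
Let $r^2=\max\{|x-a|^2,T-t\}$ be small and let $t'=T-2r^2$. We have $v(t')\ge cr^{-2\beta}$ on $B(a,r)$, and everywhere $v\ge-C$ and $v_t-\Delta v\ge-C$. Since $t-t'\in[r^2,2r^2]$, the heat kernel gives $v(x,t)\ge c'r^{-2\beta}-C$.
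\end{proof}

\subsection{The neutral modes}
The results of this subsection go back to \cite{FK,FL,Ve}, and the cone argument to \cite{MZ98}. We prove them because we need a uniform version in a bounded domain.

Assume that $|w_a|\le M$ and $d(a)\ge d_0$, and put $h=w_a-\kappa$. In $\Omega_s$ we have
\[
h_s=\cL h+Q(h),\qquad Q(h)=\frac p{2\kappa}h^2+O(|h|^3).
\]
Stopping the process $Y_t$ at the boundary, we obtain for $0\le t\le3$, with errors measured in $\|\cdot\|_6$,
\begin{equation}\label{duh}
h(s+t)=\cU(s+t,s)h(s)+\varpi(s)=e^{t\cL}h(s)+\int_0^te^{(t-t')\cL}Q(h(s+t'))\,dt'+\varpi(s).
\end{equation}
Here $\cU$ is the evolution operator in $\R^N$ with $V=Q(h)/h=O(|h|)$. For integer $n$ define $m_n^\pm$, $m_n^0$ and $A_n$ by
\[
m_n^+=\|P_+h(n)\|,\quad m_n^0=\|P_0h(n)\|,\quad m_n^-=\|P_-h(n)\|+e^{-n},\quad P_0h(n)=-\frac\kappa{4p}H_{A_n}.
\]

\begin{lemma}\label{cones}
For every $\gamma\in(0,1)$ there are $\eps_1>0$ and $n_1$, depending on $\gamma$, $M$ and $d_0$, with the following property. If $n_0\ge n_1$ and $\|h(s)\|\le\eps_1$ for all $s\ge n_0$, then for $n\ge n_0$:
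\begin{itemize}
\item[i)] $m_n^+\le\gamma(m_n^0+m_n^-)$;
\item[ii)] if $m_n^->\gamma m_n^0$, then $m_{n+1}^-\le e^{-1/4}m_n^-$;
\item[iii)] if $m_n^-\le\gamma m_n^0$, then $m_k^-\le\gamma m_k^0$ for all $k\ge n$. Moreover, for $k\ge n+2$ and $s\in[k,k+1]$,
\begin{gather}
\|h(s)\|_6\le C|A_k|,\qquad\Big\|h(s)+\frac\kappa{4p}H_{A_k}\Big\|\le C\gamma|A_k|,\label{shape}\\
|A_{k+1}-A_k+A_k^2|\le C\gamma|A_k|^2,\label{ricc}
\end{gather}
with $C$ independent of $\gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $m_n=m_n^++m_n^0+m_n^-$. By \eqref{duh} and \eqref{FK1}, we can choose $\eps_1\le\gamma$ and $n_1$ so that
\[
m_{n+1}^+\ge e^{1/2}m_n^+-\eta m_n,\qquad|m_{n+1}^0-m_n^0|\le\eta m_n,\qquad m_{n+1}^-\le e^{-1/2}m_n^-+\eta m_n,
\]
with $\eta$ as small as we wish compared with $\gamma$. If i) failed at some $n$, it would fail at all later times, with $m^+_{k+1}\ge\frac32m^+_k$. This is impossible because $h$ is bounded. Given i), the same inequalities yield ii) and the first claim of iii).

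In the situation of iii), \eqref{duh} and \eqref{nelson} give $\|h(s)\|_6\le Cm_{k-2}\le Cm_k^0$, since $1+e^2>6$. Then \eqref{duh} gives the second estimate in \eqref{shape}. Projecting \eqref{duh} on the kernel, and recalling that $e^{-k}\le m_k^0$, we find
\[
P_0h(k+1)-P_0h(k)=\frac p{2\kappa}P_0\big[(P_0h(k))^2\big]+O(\gamma|A_k|^2).
\]
By \eqref{wick} this is \eqref{ricc}.
\end{proof}

\begin{proposition}\label{class}
Assume that $w_a$ is bounded, $a\in\Omega$ and $\|h(s)\|\to0$. Then there are symmetric matrices $M_n$ such that, for $s\in[n,n+1]$,
\begin{equation}\label{exp}
\|h(s)\|_6=O(n^{-1}),\qquad\Big\|h(s)+\frac\kappa{4pn}H_{M_n}\Big\|=o(n^{-1}),\qquad\la h(s),1\ra=O(n^{-2}).
\end{equation}
Moreover $M_{n+1}-M_n=o(n^{-1})$, and each of the ordered eigenvalues of $M_n$ tends to $0$ or to $1$. Either $\|h(s)\|$ decays exponentially and $M_n=0$, or $M_n=nA_n$ and $|M_n|\to1$.
\end{proposition}

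\begin{proof}
Suppose that, for some $\gamma$, $m_n^->\gamma m_n^0$ for all large $n$. Then $\|h(s)\|$, and hence $\|h(s)\|_6$, decays exponentially, and we take $M_n=0$.

Otherwise iii) applies for every $\gamma$, so that $A_{n+1}=A_n-A_n^2+o(|A_n|^2)$. The eigenvalues $\lambda_1\ge\dots\ge\lambda_N$ of $A_n$ then have increments $-\lambda_i^2+o(|A_n|^2)$. If $-\lambda_N\ge\lambda_1$ at some large $n$, this inequality persists and $|A_n|$ increases from then on, although $A_n\to0$. Hence $|A_n|=\lambda_1$, and $n\lambda_1\to1$. The bounded sequences $\xi_i=n\lambda_i$ have increments $\frac1n\big(\xi_i(1-\xi_i)+o(1)\big)$, so each of them tends to $0$ or to $1$. With $M_n=nA_n$ we get
\[
M_{n+1}-M_n=\tfrac1n(M_n-M_n^2)+o(n^{-1})=o(n^{-1}),
\]
and \eqref{shape} gives the first two estimates in \eqref{exp}.

In both cases \eqref{duh} gives $\la h(s+1),1\ra=e\la h(s),1\ra+O(s^{-2})$. Since $h$ is bounded, the last estimate in \eqref{exp} follows.
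\end{proof}

Property (c) holds exactly when $M_n\to I$. Otherwise we call $a$ \emph{degenerate}; then $M_n$ has an eigenvalue tending to zero.

\section{Asymptotic spectral analysis}\label{sLin}

In this section $v$ satisfies the conclusions of Proposition \ref{const}, and $a$ is a blow-up point. If $\phi$ solves \eqref{lin}, then $\Phi(y,s)=(T-t)^\beta\phi(x,t)$ solves $\Phi_s=(\cL+V)\Phi$ in $\Omega_s$, where
\[
V=f'(w_a)-f'(\kappa)=\frac p\kappa h+O(h^2).
\]
From now on $\cU$ is the Dirichlet evolution operator of this equation. We decompose
\[
\Phi_n:=\Phi(n)=\alpha_n+g_n\cdot y+\Phi_n^\perp,
\]
with $\Phi_n^\perp$ orthogonal to the affine functions. By \eqref{exp}, on $[n,n+1]$ we have $\|V\|_6=O(n^{-1})$, $\la V,1\ra=O(n^{-2})$ and $\|V+\frac1{4n}H_{M_n}\|=o(n^{-1})$. So Lemma \ref{FK} and \eqref{wick} give $\cU(n+1,n)=e^{\cL}+O(n^{-1})$, together with
\begin{align}
\alpha_{n+1}&=e\,\big(1+O(n^{-2})\big)\alpha_n+O(n^{-1})\|\Phi_n-\alpha_n\|,\label{r0}\\
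g_{n+1}&=e^{1/2}\Big(I-\frac{M_n}n\Big)g_n+o(n^{-1})|g_n|+O(n^{-1})\big(|\alpha_n|+\|\Phi_n^\perp\|\big),\label{r1}\\
\|\Phi_{n+1}^\perp\|&\le\|\Phi_n^\perp\|+O(n^{-1})\|\Phi_n\|.\label{r2}
\end{align}

\begin{lemma}\label{ell}
We have $\|\cU(s,s')\|\le Ce^{s-s'}$ for $s\ge s'\ge-\log T$. The limit $\ell_a(\phi)=\lim_ne^{-n}\alpha_n$ exists, and for large $n$
\begin{equation}\label{ellest}
|\ell_a(\phi)-e^{-n}\alpha_n|\le Cn^{-1}e^{-n}\|\Phi_n\| .
\end{equation}
Moreover $\ell_a(v_t)=\beta\kappa$.
\end{lemma}

\begin{proof}
Put $a_k=e^{-k}|\alpha_k|$ and $b_k=e^{-k}\|\Phi_k-\alpha_k\|$. For large $k$,
\[
a_{k+1}\le\Big(1+\frac{C_1}{k^2}\Big)a_k+\frac{C_1}kb_k,\qquad b_{k+1}\le\frac23b_k+\frac{C_1}ka_k .
\]
So $a_k+3C_1b_k/k$ grows at most by a factor $1+O(k^{-2})$ at each step. For $k\ge n$ it follows that
\[
a_k\le C(a_n+b_n),\qquad b_k\le(\tfrac23)^{k-n}b_n+Ck^{-1}(a_n+b_n).
\]
This bounds $\cU$ for large integer times, and hence for all times, because $V$ is bounded. By \eqref{r0}, the increments of $e^{-k}\alpha_k$ are $O(a_kk^{-2}+b_kk^{-1})$, and summing them gives \eqref{ellest}. Finally, $v_t$ solves \eqref{lin} and rescales to $e^s(\Delta w_a+f(w_a))$. The bracket is bounded and tends locally uniformly to $f(\kappa)=\beta\kappa$.
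\end{proof}

For $\psi\in C_0(\Omega)$, let $\phi_\psi$ be the solution of \eqref{lin} with initial value $\psi$, and let
\[
\chi_\psi=\phi_\psi-\frac{\ell_a(\phi_\psi)}{\beta\kappa}\,v_t ,
\]
so that $\ell_a(\chi_\psi)=0$. For each $t<T$ the functions $\phi_\psi(t)$ are dense in $L^2(\Omega)$. Indeed, this is equivalent to backward uniqueness for the adjoint equation, which holds since $f'(v)$ is bounded on $[0,t]$ (see \cite{LM}).

\begin{lemma}\label{two}
If $a\ne a'$ are blow-up points, then $\ell_a(\phi_\psi)\neq\ell_{a'}(\phi_\psi)$ for some $\psi\in C_0(\Omega)$.
\end{lemma}

\begin{proof}
Let $\phi$ be the solution of \eqref{lin}, starting at $s=n$, for which $\Phi_n$ is the characteristic function of the unit ball in the variables centered at $a$. By \eqref{ellest}, $e^n\ell_a(\phi)$ has a positive limit as $n\to\infty$. In the variables centered at $a'$ we have $\|\Phi_n\|\to0$, so $e^n\ell_{a'}(\phi)\to0$. Fix $n$ large and use the density of the $\phi_\psi$.
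\end{proof}

\begin{lemma}\label{tilt}
Let $a$ be degenerate. Then there is a nonempty open set of $\psi\in C_0(\Omega)$ for which the rescaling $\Phi$ of $\chi_\psi$ satisfies, for some $c>0$ and all large $n$,
\begin{equation}\label{tiltest}
\|\Phi_n-g_n\cdot y\|=o(|g_n|),\qquad|g_n|\ge c\,e^{n/2}n^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Consider solutions with $\ell_a(\phi)=0$. By \eqref{ellest} they satisfy $|\alpha_n|\le Cn^{-1}\|\Phi_n\|$. Put $\xi_n=e^{-n/2}M_ng_n$ and $\zeta_n=e^{-n/2}(I-M_n)g_n$. We claim that, for large $n$, the conditions
\begin{equation}\label{cone}
\|\Phi_n^\perp\|<n^{-1/2}|g_n|,\qquad|\xi_n|<|\zeta_n|
\end{equation}
pass from $n$ to $n+1$.

By \eqref{r1} we have $|g_{n+1}|\ge\frac32|g_n|$, so \eqref{r2} preserves the first condition. Next we use \eqref{r1} together with $M_{n+1}-M_n=o(n^{-1})$ and $M_n^2-M_n\to0$, and find
\[
\xi_{n+1}=\big(1-\tfrac1n\big)\xi_n+o(n^{-1})|\zeta_n|,\qquad\zeta_{n+1}=\zeta_n+o(n^{-1})|\zeta_n| .
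\]
This preserves the second condition. It also gives $|\zeta_{n+1}|\ge(1-\frac1{8n})|\zeta_n|$, whence \eqref{tiltest}.

Now fix $n$ large and a unit vector $\mathbf e$ with $|M_n\mathbf e|<\frac14$. By \eqref{ellest} there is $c_n=O(n^{-1})$ such that the solution with $\Phi_n=\mathbf e\cdot y+c_n$ in $\Omega_n$ has $\ell_a=0$. This solution satisfies \eqref{cone}. At time $s=n$, the rescaled $\chi_\psi$ depend continuously on $\psi$ and are dense in the kernel of $\ell_a$ in $L^2(\Omega_n,\rho\,dy)$. So \eqref{cone} holds for a nonempty open set of $\psi$.
\end{proof}

\section{A sufficient condition for {\rm(a)--(c)}}\label{sSuff}

Let $v_0$ be $\psi$-differentiable, and put $\tau(\delta)=T(\delta)-T(0)=O(\delta)$. When $p<2$ we shall also assume that
\begin{equation}\label{int}
\int_0^T\!\!\int_\Omega|v|^{p-2}\,dx\,dt<\infty .
\end{equation}
Let $G$ be the Dirichlet heat kernel of $\Omega$ and let $a$ be a blow-up point. For $|y_0|\le1$ and large $n$ we define
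\[
\varrho_{n,y_0}(y)=\frac{e^{-Nn/2}}{\rho(y)}\,G\big(a+e^{-n/2}y_0,\ a+e^{-n/2}y,\ e^{-n}\big).
\]
Then $0\le\varrho_{n,y_0}\le\rho(y-y_0)/\rho(y)\le e^{|y|/2}$, and $\|\varrho_{n,y_0}-\rho(\cdot-y_0)/\rho\|=\varpi(n)$. The following inequality is the core of the proof.

\begin{proposition}\label{core}
Under these assumptions, let $\Phi$ and $\Upsilon$ be the rescalings of $\phi_\psi$ and $v_t$ at $a$. There is $C$ such that, for all small $|\delta|$, all large $n$ and all $|y_0|\le1$,
\begin{equation}\label{star}
\big\la\delta\,\Phi_n+\tau(\delta)\Upsilon_n,\ \varrho_{n,y_0}\big\ra\le C\delta^2e^n+\frac Cn .
\end{equation}
\end{proposition}

\begin{proof}
Write $\tau=\tau(\delta)$ and $\varrho=\varrho_{n,y_0}$. Comparing with a fixed $v^q$, $q_+<q<0$, we see that $v^\delta\ge-C_0$ for all small $|\delta|$. Let $\vartheta(t)$ be smooth, equal to $0$ for $t\le T/4$ and to $1$ for $t\ge T/2$. Put
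\[
\tilde v(t)=v^\delta(t+\tau\vartheta(t)),\qquad z=\tilde v-v .
\]
Then $\tilde v$ is defined on $[0,T)$, and it solves the equation for $t\ge T/2$. Let $Z$ be the rescaling of $z$ by \eqref{sim}.

\smallskip
\textbf{Step 1.} \textsl{We show that $\la Z(n),\varrho\ra\le C/n$.}
We argue as in \cite{Ka}. For $b\in\Omega$ let $m(t)=\int_\Omega G(b,x,T-t)\tilde v(x,t)\,dx$. By Jensen's inequality, $m'\ge(m^+)^p-C_0^p$ on $[T/2,T)$. Since $m$ is finite on this interval, it follows that $m\le\kappa(T-t)^{-\beta}+C_0$. Take $b=a+e^{-n/2}y_0$ and $T-t=e^{-n}$. We obtain
\[
\la w_a(n)+Z(n),\varrho\ra\le\kappa+C_0e^{-\beta n},
\]
while $\la w_a(n),\varrho\ra\ge\kappa-C/n$ by \eqref{exp}.

\smallskip
\textbf{Step 2.} \textsl{The error of the linearization.}
We have $\tilde v_t-\Delta\tilde v-f(\tilde v)=\tau\vartheta'\,v^\delta_t(t+\tau\vartheta)$. For constant $\tau'=O(\delta)$, the difference $v^\delta(\cdot+\tau')-v$ is $O(\delta)$ on $[T/8,3T/4]$ and solves a linear equation with a H\"older continuous potential. By Schauder estimates, $v_t^\delta(t+\tau\vartheta)=v_t(t)+O(\delta)$ on $[T/4,T/2]$. Hence $\zeta=z-\delta\phi_\psi-\tau\vartheta v_t$ satisfies $\zeta(0)=0$ and
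\begin{equation}\label{zeta}
\zeta_t-\Delta\zeta-f'(v)\zeta=R+O(\delta^2)\mathbf 1_{\{t\le T/2\}},\qquad R=f(\tilde v)-f(v)-f'(v)z .
\end{equation}
Recall that $v,\tilde v\ge-C_0$. If $v\ge M_0:=\beta^{1/p}C_0$, the tangent to $f$ at $v$ lies below the graph of $f$ on $[-C_0,\infty)$, so $R\ge0$. If $v\le M_0$, then
\begin{equation}\label{Rminus}
R\ge-C\min\{1,Bz^2\},\qquad B=\begin{cases}1&\mbox{if }p\ge2,\\|v|^{p-2}&\mbox{if }p<2.\end{cases}
\end{equation}
For $p\ge2$ this holds because $f''$ is bounded from below on $[-C_0,\infty)$. For $p<2$ one distinguishes the cases $|z|\le|v|/2$ and $|z|>|v|/2$.

To bound $z$, note that $z=O(\delta)$ on $[0,T/2]$. Afterwards, as long as $\|z\|_\infty\le(T-t)^{-\beta}$, it solves a linear equation with potential at most $K/(T-t)$, for a constant $K>0$. By Gronwall's lemma and a continuity argument,
\begin{equation}\label{zbound}
\|z(t)\|_\infty\le C|\delta|(T-t)^{-K}\qquad\mbox{for }T-t\ge|\delta|^{1/(2K)} .
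\end{equation}

\smallskip
\textbf{Step 3.} \textsl{The adjoint solution.}
Let $\varsigma(s)=\cU(n,s)^*\varrho\ge0$ for $s\le n$. By Lemma \ref{ell}, $\|\varsigma(s)\|\le Ce^{n-s}$. For $s\le n-1$ we have $\varsigma(s)\le Ce^{\cL_0}\varsigma(s+1)$, so \eqref{nelson} gives $\varsigma(y,s)\le Ce^{n-s}e^{|y|^2/8}$. The same bound holds for $n-1\le s\le n$, because $\varrho\le e^{|y|/2}$. By Duhamel's formula and \eqref{zeta},
\[
\la Z(n)-\delta\Phi_n-\tau\Upsilon_n,\varrho\ra=\int_0^{T-e^{-n}}\!\!\!\int_\Omega\Gamma\,\big(R+O(\delta^2)\mathbf 1_{\{t\le T/2\}}\big)\,dx\,dt ,
\]
where
\[
0\le\Gamma=(T-t)^{\beta-\frac N2}\varsigma\rho\le Ce^n(T-t)^{1+\beta-\frac N2}\exp\Big(-\frac{|x-a|^2}{8(T-t)}\Big).
\]
By Proposition \ref{const}, the set $\{v\le M_0\}\cup\{t\le T/2\}$ stays away from $(a,T)$. On this set, therefore, $\Gamma\le Ce^ne^{-c/(T-t)}$, and outside it the integrand is nonnegative. For $T-t\ge|\delta|^{1/(2K)}$ we use \eqref{Rminus}, \eqref{zbound} and \eqref{int}. For the remaining times we use $R\ge-C$ and $e^{-c/(T-t)}\le C\delta^2$. The integral is thus at least $-C\delta^2e^n$, and \eqref{star} follows from Step 1.
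\end{proof}

We say that $v_0$ is \emph{$\psi$-regular} if it is $\psi$-differentiable, if \eqref{int} holds in the case $p<2$, and if there is an integer $k$ with this property: for every $j\ge k$, the set
\begin{equation}\label{second}
\{\delta:\ |\tau(\delta)-T'(0)\delta|\le k\delta^2\}
\end{equation}
meets each of the two intervals $\pm[2^{-j},2^{1-j}]$ in a set of positive measure. The existence time is lower semicontinuous on $C_0(\Omega)$, and the solution depends continuously on the data. Using also the monotonicity of $T(q)$ and Fubini's theorem, we see that the $\psi$-regular data form a Borel subset $\mathcal R_\psi$ of $\cB^+$.

\begin{lemma}\label{ae}
For every $v_0$ and almost every $q>q_+$, we have $v_0+q\psi\in\mathcal R_\psi$.
\end{lemma}

\begin{proof}
Let $I\subset(q_+,\infty)$ be a compact interval. If $p<2$, then \eqref{hopf} gives
\[
\int_{I\cap\{T(q)>t\}}|v^q(x,t)|^{p-2}\,dq\le C\,d(x)^{p-2}.
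\]
The right-hand side is integrable on $\Omega$, so \eqref{int} holds for almost every $q\in I$. Hence Proposition \ref{core} applies at almost every $q$.

Multiply \eqref{star}, with $y_0=0$, by $e^{-n}$ and let $n\to\infty$. By Lemma \ref{ell},
\[
\delta\,\ell_a(\phi_\psi)+\beta\kappa\,\tau(\delta)\le C\delta^2
\]
for all small $\delta$ of either sign. Since $T$ is differentiable at $q$, it follows that
\begin{equation}\label{deriv}
T'(q)=-\frac{\ell_a(\phi_\psi)}{\beta\kappa},\qquad T(q+\delta)\le T(q)+T'(q)\delta+C\delta^2 .
\end{equation}

Let $E_k$ be the measurable set of $q$ for which $|T'(q)|\le k$ and the inequality in \eqref{deriv} holds with $C=k$ for all $|\delta|<1/k$. These sets cover almost all of $I$. On an open interval $J$ of length $1/k$ which meets $E_k$, define
\[
\widehat T(q')=\inf_{q\in E_k\cap J}\big\{T(q)+T'(q)(q'-q)+k(q'-q)^2\big\}.
\]
Then $\widehat T=T$ on $E_k\cap J$, and $\widehat T(q')-kq'^2$ is finite and concave. So $\widehat T$ has a second order Taylor expansion at almost every point. If such a point $q\in E_k\cap J$ is also a density point of $E_k$, then the condition on \eqref{second} holds at $q$, with a possibly larger $k$.
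\end{proof}

\begin{theorem}\label{suff}
Let $(\psi_j)$ be positive directions with dense linear span. If $v_0\in\mathcal R_{\psi_j}$ for every $j$, then $v_0\in\cN^+$.
\end{theorem}

\begin{proof}
Proposition \ref{const} gives (a), and it shows that all blow-up points are interior. By \eqref{deriv}, $\ell_a(\phi_{\psi_j})$ does not depend on the blow-up point $a$. By linearity and continuity the same is true of $\ell_a(\phi_\psi)$ for every $\psi\in C_0(\Omega)$. So Lemma \ref{two} gives (b).

Now let $\Phi$ be the rescaling of $\chi_{\psi_j}$. By \eqref{deriv}, $\chi_{\psi_j}=\phi_{\psi_j}+T'(0)v_t$. Since $\|\Upsilon_n\|\le Ce^n$, inequality \eqref{star} shows that for small $\delta$ in the set \eqref{second}
\[
\delta\,\la\Phi_n,\varrho_{n,y_0}\ra\le C\delta^2e^n+\frac Cn .
\]
We may choose $\delta$ of either sign, with $|\delta|$ comparable to $e^{-n/2}n^{-1/2}$. This yields
\begin{equation}\label{small}
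\sup_{|y_0|\le1}|\la\Phi_n,\varrho_{n,y_0}\ra|=O\big(e^{n/2}n^{-1/2}\big).
\end{equation}
By linearity, \eqref{small} holds for the rescaling of $\chi_\psi$ whenever $\psi$ is in the span of the $\psi_j$.

If $a$ were degenerate, this span would contain a $\psi$ for which \eqref{tiltest} holds. Taking $y_0=g_n/|g_n|$, we would get
\[
\la\Phi_n,\varrho_{n,y_0}\ra=(1+o(1))|g_n|\ge\tfrac c2\,e^{n/2}n^{-1/4},
\]
which contradicts \eqref{small}. This proves (c).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sMain}

It remains to prove stability, for all $p>1$. We first show that the Green function of \eqref{lin} stays concentrated at the parabolic scale.

\begin{lemma}\label{tight}
Let $v$ solve \eqref{P} on $[0,t_*)$ with $|v|\le M(t_*-t)^{-\beta}$. Let $\Gamma(x,t')$, $t'<t$, be the Green function of \eqref{lin} with pole $(b,t)$, where $t<t_*$ and $d(b)\ge d_0$. There are $C_2=C_2(M)$ and $\eta_1=\eta_1(M,d_0)>0$ such that, if $t_*-t'\le\eta_1$, then
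\[
\int_\Omega\Gamma(x,t')\,\exp\Big(\frac{|x-b|}{\sqrt{t_*-t'}}\Big)dx\le C_2\int_\Omega\Gamma(x,t')\,dx .
\]
\end{lemma}

\begin{proof}
Put $y=(x-b)/\sqrt{t_*-t'}$ and $\Theta=\exp\sqrt{1+|y|^2}$. Let $\chi\in C_c^\infty(\Omega)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B(b,d_0/2)$. Define $m_1=\int\Gamma\Theta\,dx$ and $m_0=\int\Gamma\chi\,dx$, and let a prime denote the derivative with respect to $\log(t_*-t')$.

We have $0\le(t_*-t')f'(v)\le K=pM^{p-1}$. Also, $\cL_0\Theta+K\Theta\le-\Theta+C_1\mathbf 1_{\{|y|\le C_1\}}$ for some $C_1=C_1(M)\ge1$. If $\eta_1$ is small, the adjoint equation therefore gives
\[
m_1'\le-m_1+C_1m_0,\qquad m_0'\ge-C\eta_1d_0^{-2}\,m_1 .
\]
Initially $m_1=e\,m_0$. Let $C_2=4C_1$ and take $\eta_1$ so small that $CC_2\eta_1d_0^{-2}\le\frac12$. Then $(m_1-C_2m_0)'<0$ whenever $m_1=C_2m_0$, so $m_1\le C_2m_0$ throughout.
\end{proof}

\begin{proposition}\label{open}
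The set $\cN^+$ is open.
\end{proposition}

\begin{proof}
Let $v_0\in\cN^+$, with blow-up time $T$ and blow-up point $a$. Choose $M\ge2\kappa$ with $|v|\le M(T-t)^{-\beta}$. Tildes refer to a solution whose initial value $\tilde v_0$ is close to $v_0$, and the constants below do not depend on $\tilde v_0$. We have $\tilde v\to v$ and $\tilde v_t\to v_t$ uniformly on compact subintervals of $(0,T)$ as $\tilde v_0\to v_0$. Comparing with a spatially constant negative solution, from a time shortly before $T$, we find $\eta_0>0$ such that $\tilde v\ge-C$ for $t<\min\{\widetilde T,T+\eta_0\}$.

\smallskip
\textbf{Step 1.} \textsl{Uniform bounds.}
Fix $\eps>0$ with $(1-\eps)^{-\beta}\le2$. The function
\[
\Lambda(t_*)=\sup_{t<t_*}\,(t_*-t)^\beta\|\tilde v(t)\|_\infty
\]
is continuous on $(0,\widetilde T)$. We claim that there is $t_1<T$ with the following property. Let $r=\sqrt{T-t_1}$ and $0<r'\le r$. Then there is $C_3$ such that, for small $\eta>0$ and $\tilde v_0$ close to $v_0$, the conditions $|t_*-T|\le\eta$, $t_*<\widetilde T$, $\Lambda(t_*)\le2M$ imply
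\begin{equation}\label{boot}
\tilde v_t\ge(1-\eps)|\tilde v|^p\ \mbox{ in }B(a,r)\times[t_1,t_*),\qquad\tilde v\le C_3\ \mbox{ in }(\Omega\setminus B(a,r'))\times[0,t_*).
\end{equation}

The function $J=\tilde v_t-(1-\eps)|\tilde v|^p$ is a supersolution of \eqref{lin} at $\tilde v$, as in Lemma \ref{FMl}. Let $R_0$ be given. Since $w_a\to\kappa$ in $C^2_{loc}$, for $t_1$ near $T$ and $\tilde v_0$ near $v_0$ we have
\[
r^{2p\beta}J(t_1)\ge\tfrac\eps2\kappa^p\ \mbox{ in }B(a,(2R_0+1)r),\qquad r^{2p\beta}J(t_1)\ge-C\ \mbox{ in }\Omega,
\]
with $C$ independent of $R_0$ and $t_1$. For $b\in B(a,r)$ and $t_1<t<t_*$ we have $J(b,t)\ge\int\Gamma(x,t_1)J(x,t_1)\,dx$. By Lemma \ref{tight}, at most a fraction $C_2e^{-R_0}$ of the mass of $\Gamma(\cdot,t_1)$ lies outside $B(b,2R_0r)$. A large $R_0$ thus gives the first inequality in \eqref{boot}.

For the second one, note that $v$ is bounded outside $B(a,r'/2)$. So $\|w_x^+(s)\|\to0$ as $s\to\infty$, uniformly for $x\notin B(a,r')$. We fix a large $s$ and apply Lemma \ref{epsreg} to $\tilde v$, with $t_*$ in place of $T$ and $2M$ in place of $M$. The claim follows.

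Integrating the first inequality in \eqref{boot} gives $\tilde v\le(1-\eps)^{-\beta}\kappa(t_*-t)^{-\beta}\le M(t_*-t)^{-\beta}$ in $B(a,r)$. Together with the second inequality and the lower bound, this yields $(t_*-t)^\beta|\tilde v|\le M$ for $t\ge t_2$, where $t_2<T$ is fixed. On $[0,t_2]$ the solution $\tilde v$ is close to $v$. Hence $\Lambda(t_*)\le\frac32M$, if $\eta$ is small and $\tilde v_0$ is close to $v_0$. As also $\Lambda(T-\eta)\le\frac32M$, continuity shows that this bound and \eqref{boot} hold for all $t_*\in[T-\eta,\min\{\widetilde T,T+\eta\})$.

Since $v(a,t)\to+\infty$, the first inequality in \eqref{boot} at $x=a$ forces $\widetilde T<T+\eta$. So $\tilde v$ satisfies (a), with $\Lambda\le2M$. As $\eta$ and $r'$ are arbitrarily small, $\widetilde T\to T$ and all blow-up points $\tilde a$ of $\tilde v$ tend to $a$ when $\tilde v_0\to v_0$.

\smallskip
\textbf{Step 2.} \textsl{Given $\eps_1>0$, there is $s_1$ such that $\|\tilde w_{\tilde a}(s)-\kappa\|\le\eps_1$ for all $s\ge s_1$, all $\tilde v_0$ near $v_0$ and all blow-up points $\tilde a$.}
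Write $\tilde w=\tilde w_{\tilde a}$. By Step 1, for every $\eps'>0$ we have $-\eps'\le\tilde w\le\kappa+\eps'$ for $s\ge s_1(\eps')$ and $\tilde v_0$ near $v_0$. Moreover $|\nabla\tilde w|\le C(M)$. The mean $m=\la\tilde w,1\ra$ satisfies $m'=\la f(\tilde w)-\beta\tilde w,1\ra+\varpi(s)$, and $f(w)-\beta w<0$ for $0<w<\kappa$.

Fix a small $\sigma>0$. By the Arzel\`a--Ascoli theorem, if $\eps'$ is small and $s_1$ is large, then $m'\le-c<0$ whenever $\sigma\le m\le\kappa-\sigma$. So if $m\le\kappa-\sigma$ at some time $s\ge s_1$, then $m\le\sigma$ at a later time. In that case $\|\tilde w^+\|<\eps_0$, and by Lemma \ref{epsreg} $\tilde a$ is not a blow-up point. Thus $m>\kappa-\sigma$, and $\|\tilde w-\kappa\|_1\le\sigma+2\eps'$. Since $\tilde w$ is bounded, the claim follows.

\smallskip
\textbf{Step 3.} \textsl{Property {\rm(c)}.}
Fix a small $\gamma$. By Step 2, Lemma \ref{cones} applies to all the $\tilde w_{\tilde a}$, from a common $n_0$. Increasing $n_0$, we may assume by (c) that $w_a$ satisfies $m_{n_0}^-<\gamma m_{n_0}^0$, and that the extreme eigenvalues of $A_{n_0+2}$ satisfy
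\begin{equation}\label{pinch}
\lambda_N>\tfrac12\lambda_1>0 .
\end{equation}
By continuity the same holds for $\tilde w_{\tilde a}$. Then \eqref{shape} and \eqref{ricc} hold for all $k\ge n_0+2$. By \eqref{ricc}, condition \eqref{pinch} passes from one step to the next, because the new value of $\lambda_N-\frac12\lambda_1$ is at least $(\frac14-C\gamma)\lambda_1^2$. Moreover $\lambda_1$ decreases at each step by an amount between $\frac12\lambda_1^2$ and $2\lambda_1^2$. So $\tilde w_{\tilde a}\to\kappa$, and the convergence is not exponential. Proposition \ref{class} and \eqref{pinch} give $\widetilde M_n\to I$.

\smallskip
\textbf{Step 4.} \textsl{Property {\rm(b)}.}
Suppose that $\tilde a\neq\tilde a'$ are blow-up points of $\tilde v$. Both are close to $a$, so there is $k\ge n_0+2$ such that $y_0=e^{k/2}(\tilde a'-\tilde a)$ satisfies $1\le|y_0|<2$. Let $A$ and $A'$ be the corresponding matrices at time $k$. Since $\tilde w_{\tilde a'}(y,k)=\tilde w_{\tilde a}(y+y_0,k)$, estimate \eqref{shape} shows that the polynomial $H_{A'}(y)-H_A(y+y_0)$ has coefficients $O(\gamma)(|A|+|A'|)$. Its quadratic part gives $|A'|\le2|A|$, and then its linear part gives $|Ay_0|\le C\gamma|A|$. For small $\gamma$ this contradicts \eqref{pinch}.
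\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{random}]
The sets $\cN^\pm$ are open by Proposition \ref{open} and by symmetry, so $\cE$ is closed. Put
\[
\cE_j=C_0(\Omega)\setminus\big(\cG_0\cup\mathcal R_{\psi_j}\cup(-\mathcal R_{\psi_j})\big).
\]
This is a Borel set. By Lemmas \ref{line} and \ref{ae}, and by symmetry, it meets every line parallel to $\psi_j$ in a null set. Suppose that $v_0\notin\cG_0$ belongs to no $\cE_j$. Since $\cB^+$ and $\cB^-$ are disjoint, either $v_0$ or $-v_0$ lies in every $\mathcal R_{\psi_j}$. By Theorem \ref{suff}, $v_0\in\cN^+\cup\cN^-$. Hence $\cE\subset\bigcup_j\cE_j$.

In Corollary \ref{random}, conditioning on the variables $X_i$, $i\ne j$, shows that the random initial value lies in $\cE_j$ with probability zero. This proves the corollary. Sequences $(\psi_j)$ as in the theorem exist: take $d$ together with the functions $d+g_j$, where the $g_j\ge0$ have dense span. If the $X_j$ are uniformly distributed on sufficiently short intervals, the corollary shows that $\cE$ has empty interior.
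\end{proof}

\section{The Cauchy problem}\label{sCauchy}

\begin{proof}[Proof of Theorem \ref{cauchy}]
The arguments of Section \ref{sMain} apply in $C_0(\R^N)$ without change, and there are no boundary terms. So $\cN^\pm$ are open.

To prove density, let $v_0\in\cB$. By symmetry we may assume that its solution is unbounded from above. Put
\[
\omega(x)=\sup_{x'\in\R^N}\big(|v_0(x')|^{1/2}+e^{-|x'|}\big)e^{-|x-x'|}.
\]
Then $\omega\in C_0(\R^N)$, $\omega\ge e^{-|x|}$ and $\omega(x)\le e^{|x-x'|}\omega(x')$. Hence, for every $k>0$, $e^{t\Delta}\omega^k$ is comparable to $\omega^k$ on bounded time intervals. We replace $C_0(\Omega)$ by the separable Banach space of continuous functions $g$ with $g/\omega\to0$ at infinity, normed by $\sup|g|/\omega$. This space contains $v_0$. We call an element $\psi$ a positive direction if $\psi\ge c\,\omega^p$. The previous sections then require three adjustments.
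\begin{itemize}
\item In \eqref{hopf}, $d$ is replaced by $\omega^p$. Since $|v^q(t_0)|\le C\omega$, Lemma \ref{FMl} holds, and so does the part of Lemma \ref{line} which concerns $\cB^\pm$.
\item In Proposition \ref{const}, $\|w_x^+(s_0)\|\to0$ as $|x|\to\infty$. By Lemma \ref{epsreg}, $v$ is bounded outside a compact set, so blow-up points exist.
\item In Step 3 of Proposition \ref{core}, the Gaussian bound gives $\Gamma\le Ce^ne^{-c/(T-t)}e^{-2|x|}$ away from $(a,T)$. It therefore suffices to require \eqref{int} with the weight $e^{-2|x|}$. This holds for almost every $q$ as in Lemma \ref{ae}, because $\omega^{p(p-2)}\le e^{|x|}$ for $1<p<2$.
\end{itemize}
Now let $(\psi_j)$ be positive directions with dense span, and let $X_j$ be independent and uniformly distributed on sufficiently short intervals $[0,\eps_j]$. Then $v_0+\sum_jX_j\psi_j$ is as close to $v_0$ as we wish. By Lemma \ref{line} it lies almost surely in $\cB^+$. By Lemma \ref{ae} it lies almost surely in every $\mathcal R_{\psi_j}$, and hence in $\cN^+$ by Theorem \ref{suff}.
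\end{proof}

\end{document}
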